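\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\def\leq{\leqslant}\def\geq{\geqslant}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\C{\mathbb C}\def\F{\mathbb F}
\def\O{\mathcal O}\def\m{\mathfrak m}
\def\gS{\mathfrak S}\def\gM{\mathfrak M}
\def\Horn{\mathcal H}\def\cR{\mathcal R}
\def\GL{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\quo}{quo}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Horn's inequalities and the tame inertia weights\\
of semi-stable representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

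\begin{abstract}
Let $K$ be a $p$-adic field with ramification index $e$. Caruso proved that
the tame inertia weights of a semi-stable representation of $G_K$ with
Hodge--Tate weights in $[0,r]$ lie in $[0,er]$. For $e(r-1)<p-1$ we show that
they are the eigenvalues of a matrix $H_1+\dots+H_e+[M,M^*]$, where each $H_i$
is Hermitian with the Hodge--Tate weights as eigenvalues and $M$ is a nilpotent
matrix bounded by the monodromy.

For crystalline representations this says that Horn's inequalities hold. We
prove that they are necessary and sufficient for the existence of a crystalline
lift in the range $e(r-1)\leq p-1$. The prime, the dimension and the Hodge
numbers are arbitrary, and there is no genericity hypothesis.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $p$ is a prime and $K$ is a complete discretely valued field of
characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. We
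write $K_0=W(k)[1/p]$ and $e=[K:K_0]$, and we fix a uniformiser $\pi$. Let
$G_K$ be the absolute Galois group and $I_K$ its inertia subgroup. The
cyclotomic character has Hodge--Tate weight $1$.

An irreducible $\F_p$-representation of $I_K$ of dimension $d$ is given by a
product $\theta_1^{m_1}\cdots\theta_d^{m_d}$ of the fundamental characters of
level $d$ (\cite[\S1]{Ser}). If we collect such exponents over the
Jordan--H\"older factors of a representation of dimension $n$, we obtain a list
of $n$ integers, which we call a \emph{system of inertial weights}. There are
many systems, but at most one has all its entries in $[0,p-2]$. We write
$\preceq$ for the dominance order on lists (see \S\ref{sec:filt}).

\begin{theo}\label{th:geom}
Let $X$ be proper and smooth over $K$, with semi-stable reduction, and let
$r\geq0$. Let $\lambda$ be the list in which $i$ occurs
$h^{i,r-i}=\dim H^{r-i}(X,\Omega^i)$ times, and let $N$ be the monodromy
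operator on the Hyodo--Kato cohomology in degree $r$. Assume that
$e(r-1)<p-1$, or that $e(r-1)=p-1$ and $N=0$.

Then the semisimplified reduction of the dual of
$H^r_{\text{\'et}}(X_{\bar K},\Q_p)$ has a system of inertial weights
$\mu\preceq e\lambda$ which is the spectrum of a complex matrix
$$H_1+\dots+H_e+MM^*-M^*M,$$
where each $H_i$ is Hermitian with spectrum $\lambda$, and
$\rk M^j\leq\rk N^j$ for all $j\geq1$.
\end{theo}

The starting point is the theorem of Caruso \cite{Car06} that the weights lie
in $[0,er]$. It is a variant of a conjecture of Serre, which Caruso later
proved in \cite{Car08}, and it has content only when $er<p-1$. In that range,
Caruso and Savitt \cite{CS} obtained the inequality of polygons
$\mu\preceq e\lambda$. The new part of Theorem~\ref{th:geom} is the expression
of $\mu$ as a spectrum. When $X$ has good reduction, it says that $\mu$
satisfies all of Horn's inequalities, of which those of Caruso and Savitt are
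the simplest family. For instance, if $e=2$ and $\lambda=(0,0,2)$, the polygons
allow $\mu=(1,1,2)$, but a sum of two matrices of rank one is singular in
dimension three. Theorem~\ref{th:ineq} gives a version with no restriction on
$e$ or $r$.

\medskip

For crystalline representations no further constraint exists. To state this,
let $k$ be finite and let $\bar\rho:G_K\to\GL_n(\bar\F_p)$ be semisimple. Each
irreducible summand is induced from a character of an unramified extension,
with residue field $k'$ say. On inertia this character is a product
$\prod_{\tau:k'\to\bar\F_p}\omega_\tau^{m_\tau}$ of fundamental characters.
For $\sigma:k\to\bar\F_p$, let $\mu_\sigma$ be the list of the $m_\tau$ with
$\tau|_k=\sigma$, taken over all summands. We again call the family
$(\mu_\sigma)$ a system of inertial weights. We write $\kappa|\sigma$ for the
$e$ embeddings $\kappa:K\to\bar\Q_p$ above $\sigma$.

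\begin{theo}\label{th:iff}
Let $K/\Q_p$ be finite. For each $\kappa$, let $r_\kappa\geq1$ be an integer
and let $\lambda_\kappa$ be a list of $n$ integers in $[0,r_\kappa]$,
repetitions allowed. Assume that
\begin{equation}\label{eq:bound}
\sum_{\kappa|\sigma}(r_\kappa-1)\leq p-1\qquad\text{for all }\sigma.
\end{equation}
For a semisimple $\bar\rho:G_K\to\GL_n(\bar\F_p)$ the following are
equivalent:
\begin{itemize}
\item[i)] $\bar\rho$ has a crystalline lift with labelled Hodge--Tate weights
$(\lambda_\kappa)$;
\item[ii)] $\bar\rho$ has a system of inertial weights in which each
$\mu_\sigma$ is the spectrum of a sum $\sum_{\kappa|\sigma}H_\kappa$, with
$H_\kappa$ Hermitian of spectrum $\lambda_\kappa$;
\item[iii)] $\bar\rho$ has a system of inertial weights such that each
$V(\mu_\sigma)$ occurs in $\bigotimes_{\kappa|\sigma}V(\lambda_\kappa)$, where
$V(\nu)$ is the irreducible representation of $\GL_n(\C)$ of extremal weight
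$\nu$.
\end{itemize}
\end{theo}

For $e=1$ the condition reads $\mu=\lambda$, and the theorem is due to Fontaine
and Laffaille \cite{FL} and, for weights up to $p$, to Bartlett \cite{Bar20}.
Still for $e=1$, Bhatt, Gee and Kisin \cite{BGK} give a necessary condition in
all weights. In the ramified case with $n=2$, the theorem overlaps with the
work of Gee, Liu and Savitt \cite{GLS15} and of Bartlett \cite{Bar21}. In
higher dimension the closest work is \cite{Bar23} (see also \cite{BLL}). There
Bartlett shows that, if $\sum_{\kappa|\sigma}r_\kappa\leq p$, the reduction of
a crystalline Breuil--Kisin module lies in a degeneration of a product of flag
varieties. He deduces one inequality in the Breuil--M\'ezard conjecture for
regular weights. That paper does not construct lifts, and its cycle identities
require the weights to be regular, which the Hodge numbers of a variety rarely
allow.

\medskip

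Section 2 presents the objects. In Section 3 we find an integral basis of a
Breuil--Kisin module that is horizontal to a prescribed order; the idea of
truncating the horizontal sections comes from \cite{GLS14} and \cite{Bar23}. In
Section 4 we deduce the inequalities by counting zeros of Pl\"ucker vectors.
Section 5 solves an interpolation problem for polynomial matrices, and Section
6 turns its solutions into crystalline representations. Section 7 contains the
proof of Theorem~\ref{th:geom}. It also shows that \eqref{eq:bound} cannot be
relaxed for $K=\Q_p$, and that our necessary conditions are not sufficient when
$N\neq0$. We do not determine all the reductions in that case.

\section{Presentation of the objects}

\subsection{Filtered spaces and Hermitian matrices}\label{sec:filt}

For a list $\lambda$ of $n$ real numbers and $J\subset\{1,\dots,n\}$, put
$\lambda_J=\sum_{j\in J}\lambda_j$. Let $|\lambda|$ be the sum of all entries
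and $\ell_m(\lambda)$ the sum of the $m$ smallest. Then $\mu\preceq\lambda$
means that $\ell_m(\mu)\geq\ell_m(\lambda)$ for all $m$ and $|\mu|=|\lambda|$.
In a sum $\sum_\kappa\lambda_\kappa$ the lists are first put in increasing
order. We write $x^\lambda=\diag(x^{\lambda_j})$.

For integer lists $\lambda_\kappa$, let $\Horn((\lambda_\kappa))$ be the set of
integer lists that are the spectrum of a sum of Hermitian matrices with spectra
$\lambda_\kappa$. By Klyachko \cite{Kly} and Knutson and Tao \cite{KT} (see
\cite{Ful} for any number of factors),
\begin{equation}\label{eq:KT}
\mu\in\Horn((\lambda_\kappa))\iff
V(\mu)\subset\textstyle\bigotimes_\kappa V(\lambda_\kappa).
\end{equation}
This is the equivalence of ii) and iii) in Theorem~\ref{th:iff}.

Filtrations are decreasing and indexed by $\Z$. The \emph{type} of a filtration
$F$ on a space $D$ is its list of jumps, with multiplicities. For $W\subset D$,
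let $\deg_FW$ be the sum of the jumps of the induced filtration. Suppose that
$F$ is split by a basis with weights $\lambda_j$, and let $(w_J)$ be the
Pl\"ucker coordinates of $W$ in this basis. Then
\begin{equation}\label{eq:deg}
\deg_FW=\min\{\lambda_J:w_J\neq0\}.
\end{equation}
If $D$ carries finitely many filtrations $F_\kappa$, we put
$\deg W=\sum_\kappa\deg_{F_\kappa}W$.

The next two propositions are forms of the standard link between stability and
moment maps (compare \cite{Kly} and \cite{Kin}).

\begin{prop}\label{prop:KN}
Let $D$ have dimension $n$ over an algebraically closed field of characteristic
$0$. Give it filtrations $F_\kappa$ of types $\lambda_\kappa$ and a nilpotent
endomorphism $N$. Let $\beta$ be a list of $n$ integers. Assume that
$\deg W\leq-\ell_{\dim W}(\beta)$ for every $N$-stable $W$, with equality for
$W=D$. Then there are complex matrices such that
$$\textstyle\sum_\kappa H_\kappa+H_0+[M,M^*]=0,$$
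where $H_\kappa$ is Hermitian with spectrum $\lambda_\kappa$, $H_0$ is
Hermitian with spectrum $\preceq\beta$, and $\rk M^j\leq\rk N^j$ for all $j$.
\end{prop}

\begin{proof}
By the Lefschetz principle we may work over $\C$. Put $s=\deg D/n$, and suppose
first that $\deg W\leq s\dim W$ for all $N$-stable $W$. Let $w$ be the tensor
product of Pl\"ucker vectors of all the $F_\kappa^i$ other than $0$ and $D$.

The closure $\mathcal Z$ of the $\mathrm{SL}(D)$-orbit of $(N,w)$ does not meet
the locus $\{w=0\}$. Otherwise, by the Hilbert--Mumford criterion
\cite[Theorem 1.4]{Kem}, some one-parameter subgroup would send $w$ to $0$ and
$N$ to a limit. The sums $W^a$ of its weight spaces of weight $\geq a$ would be
$N$-stable. But then the lowest weight occurring in $w$ is
$\sum_a(\deg W^a-s\dim W^a)\leq0$, a contradiction.

Hence some invariant polynomial, homogeneous of positive degree in the second
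variable, is a non-zero constant on $\mathcal Z$. So there are $a,b>0$ with
$\|w'\|\geq a(1+\|M\|)^{-b}$ for all $(M,w')\in\mathcal Z$, and the function
$\tr(MM^*)+\log\|w'\|^2$ has a minimum on $\mathcal Z$. There $w'$ is attached
to filtrations $F'_\kappa$ of types $\lambda_\kappa$, because flag varieties
are compact. Let $H_\kappa$ be the Hermitian matrix with spectrum
$\lambda_\kappa$ whose eigenspaces split $F'_\kappa$. Differentiating at the
minimum shows that $\sum H_\kappa+[M,M^*]$ is orthogonal to all traceless
Hermitian matrices. It is therefore the scalar $s$.

In general, apply this to the graded pieces of the Harder--Narasimhan
filtration by $N$-stable subspaces $W_i$, and take the direct sum. Let $H_0$
act on each piece by minus its slope. For $m=\dim W_i$, the sum of the $m$
smallest eigenvalues of $H_0$ is $-\deg W_i\geq\ell_m(\beta)$. The inequality
for the other $m$ follows from the convexity of $m\mapsto\ell_m(\beta)$.
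Finally $M$ is in the closure of the conjugacy class of $N$, which gives the
rank conditions.
\end{proof}

\begin{prop}\label{prop:ss}
Suppose that $\sum H_\kappa=0$, with $H_\kappa$ Hermitian of integer spectrum
$\lambda_\kappa$. Then over any algebraically closed field there are
filtrations of types $\lambda_\kappa$ such that $\deg W\leq0$ for all $W$.
\end{prop}

\begin{proof}
By Kleiman's theorem we can choose complete flags whose Schubert varieties, in
all the Grassmannians, meet properly. Take the filtrations they define. If
$\deg W>0$, the Schubert classes given by the positions of $W$ have non-zero
product. This does not depend on the field. So the corresponding Schubert
varieties for the eigenflags of the $H_\kappa$ have a common point $W'$, and
$\deg W'>0$. But $\deg W'$ is at most the trace of the compression of
$\sum H_\kappa$ to $W'$, which is $0$.
\end{proof}

\subsection{Breuil--Kisin modules}\label{sec:BK}

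We treat two situations together.
\begin{itemize}
\item[(a)] The field $k$ is algebraically closed and representations are
$\Q_p$-linear. Put $L=K_0$ and $\Sigma=\{\mathrm{id}\}$.
\item[(b)] The field $k$ is finite and representations are $L$-linear, where
$L/\Q_p$ is finite and is enlarged whenever necessary. Let $\Sigma$ be the set
of embeddings $K_0\to L$.
\end{itemize}
Let $\O$, $\m$, $\F$ be the integers, maximal ideal and residue field of $L$.
Normalise the valuation on $\bar L$ by $v(p)=e$. For $\kappa:K\to\bar L$
extending $\sigma\in\Sigma$, put $\pi_\kappa=\kappa(\pi)$.

Let $\gS=W(k)[[u]]$ in case (a) and $\gS=W(k)[[u]]\otimes_{\Z_p}\O$ in case
(b). In both cases $\gS=\prod_{\sigma}\O[[u]]$, and a subscript $\sigma$
denotes a component. The Frobenius $\phi$ of $\gS$ extends that of $W(k)$ and
sends $u$ to $u^p$; in case (b) it is $\O$-linear. The minimal polynomial $E$
of $\pi$ has components $E_\sigma=\prod_{\kappa|\sigma}(u-\pi_\kappa)$. Put
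$\Pi=\prod_{j\geq0}\phi^j(E/E(0))$. On functions of $u$, a prime denotes
$d/du$. A bar denotes reduction modulo $\m$.

Let $G_\infty$ be the absolute Galois group of $K(\pi^{1/p^\infty})$. All our
functors are contravariant. A semi-stable representation $V$ of dimension $n$
has a list $\lambda_\kappa$ of Hodge--Tate weights for each $\kappa$; in case
(a) these lists coincide. We always assume that the weights are non-negative.

\begin{theo}[Kisin {\cite[1.2.15, 1.3.8, 1.3.13, 2.1.5, 2.1.15]{Kis}}]
\label{th:kisin}
A stable lattice $T$ in a semi-stable $V$ gives a free $\gS$-module $\gM$ of
rank $n$ with a Frobenius. In any basis, its matrix
$A\in M_n(\gS)\cap\GL_n(\gS[1/E])$ has the following properties.
\begin{itemize}
\item[i)] The elementary divisors of $A_\sigma$ at $u=\pi_\kappa$ have
exponents $\lambda_\kappa$.
\item[ii)] The \'etale $\phi$-module $\bar\gM[1/u]$ corresponds to the
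restriction to $G_\infty$ of the reduction of $T$.
\item[iii)] There is a matrix $\Gamma$, with $\Pi\,\Gamma$ holomorphic on the
open unit disc, such that
\begin{equation}\label{eq:conn}
uA'+\Gamma A=pA\,\phi(\Gamma).
\end{equation}
Each component of $N_0=p\,\phi(\Gamma)(0)$ has the Jordan type of the monodromy
operator $N$ of $V$.
\end{itemize}
Conversely, let $A\in M_n(\gS)\cap\GL_n(\gS[1/E])$ satisfy \eqref{eq:conn},
with $\Pi\,\Gamma$ holomorphic and $\Gamma(0)=0$. Then there is a crystalline
$V$ for which i) holds, and ii) holds for some $G_\infty$-stable lattice $T$.
\end{theo}

Here $\Gamma$ is the matrix of $-\Pi^{-1}N_\nabla$, in Kisin's notation. Up to
sign, $p\,\phi(\Gamma)$ is the matrix of the monodromy on
$S[1/p]\otimes_{\phi}\gM$, where $S$ is Breuil's divided power ring. Liu proved
that this operator preserves $S\otimes_\phi\gM$ when $p>2$, whatever the
weights. We use this in the following form.

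\begin{theo}[Liu {\cite[\S2]{Liu}}; see also {\cite[\S4]{GLS14}}]\label{th:liu}
Let $p>2$ and let $\Gamma$ come from a $G_K$-stable lattice. Then the
coefficient of $u^i$ in $p\,\phi(\Gamma)$ has valuation at least
$-v(\lfloor i/e\rfloor!)$.
\end{theo}

\subsubsection*{The simple objects modulo $p$}

Semisimple representations in characteristic $p$ are tame, so they are
determined by their restrictions to $G_\infty$. We recall the usual description
of the irreducible ones (see for instance \cite{Bar20}). The corresponding
\'etale $\phi$-module has an $\F((u))$-basis $(\eta_i)_{i\in\Z/d\Z}$, with each
$\eta_i$ in a single component, such that
\begin{equation}\label{eq:simple}
\phi(\eta_{i-1})=b_iu^{m_i}\eta_i,\qquad b_i\in\F^\times.
\end{equation}
The systems of inertial weights are exactly those obtained from such bases by
placing $m_i$ in $\mu_\sigma$ when $\eta_i$ lies in the component $\sigma$.
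Define $y_i\in\Q$ by $py_{i-1}=m_i+y_i$. The classes modulo $\Z$ of the $y_i$
of one component describe the characters of inertia that occur. By
irreducibility they are pairwise distinct.

\section{Study of the connection}

\subsection{An almost horizontal basis}

Let $R$ be the ring of series $f=\sum f_iu^i$ with $f_i\in\prod_\sigma L$ and
$v(f_i)+i\to\infty$. It is complete for $v(f)=\min_i(v(f_i)+i)$. The valuation
of a family or of a matrix is the minimum over its entries.

Fix integers $r_\kappa\geq1$ satisfying \eqref{eq:bound}, and put
$$Q_\sigma=\prod_{\kappa|\sigma}(u-\pi_\kappa)^{r_\kappa-1},\qquad
q=\max_\sigma\deg Q_\sigma\leq p-1.$$
Weierstrass division gives $f=Q\quo(f)+\rem(f)$, with $v(\rem f)\geq v(f)$ and
$v(\quo f)\geq v(f)-q$. Both operators preserve $\gS$.

\begin{lemma}\label{lem:frame}
Let $N_0$ be a constant, integral and nilpotent matrix, and let
$C\in uM_n(R)$ satisfy $v(C)>q$. There is a unique polynomial matrix $Y$ with
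$Y(0)=1$ and $\deg Y_\sigma\leq\deg Q_\sigma$ such that
\begin{equation}\label{eq:frame}
uY'+[N_0,Y]+CY\in uQ\,M_n(R).
\end{equation}
We have $v(Y-1)\geq v(C)$, and $Y\in1+\m M_n(\gS)$. If $\tilde Y$ corresponds
to $\tilde C$, then $v(Y-\tilde Y)\geq v(C-\tilde C)$.
\end{lemma}

\begin{proof}
The operator $\mathcal D=u\frac d{du}+\mathrm{ad}\,N_0$ acts on the coefficient
of $u^i$ by $i+\mathrm{ad}\,N_0$. This is a bijective isometry for
$1\leq i\leq p-1$. Condition \eqref{eq:frame} is thus equivalent to
$$Y=1-\mathcal D^{-1}\big(u\rem(u^{-1}CY)\big).$$
Since $v(C)>0$, the right side is a contraction in $Y$. This gives existence,
uniqueness and the two estimates. For $1\leq i\leq q$, the coefficient of $u^i$
in $Y$ has valuation at least $v(C)-i>0$.
\end{proof}

\begin{cor}\label{cor:frame}
Let $V$ be semi-stable and put $C=p\,\phi(\Gamma)-N_0$. If $q\leq p-2$, then
\eqref{eq:frame} has a solution $Y\in1+\m M_n(\gS)$.
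\end{cor}

\begin{proof}
If $q=0$, take $Y=1$. Otherwise $p>2$, and $N_0$ is integral by
Theorem~\ref{th:liu}. The series $C$ involves only powers $u^i$ with $i\geq p$,
and $v(\lfloor i/e\rfloor!)\leq(i-1)/(p-1)$. Hence $v(C)\geq p-1>q$, and the
lemma applies.
\end{proof}

\subsection{The crystalline case}

The element $c=p/\phi(E)$ lies in $R$, with $v(c)=0$. Suppose that the entries
of $\lambda_\kappa$ are in $[0,r_\kappa]$. Then $B=EQA^{-1}$ lies in
$M_n(\gS)$. If we write $\Gamma=u\Theta/E$, then
$p\,\phi(\Gamma)=u^pc\,\phi(\Theta)$, and \eqref{eq:conn} becomes
\begin{equation}\label{eq:theta}
Q\Theta=-A'B+u^{p-1}c\,A\,\phi(\Theta)B.
\end{equation}
We shall use the following estimates, valid for $\Theta\in M_n(R)$ and
$f\in\gS$:
\begin{equation}\label{eq:est}
v\big(\phi(\Theta)-\phi(\Theta(0))\big)\geq v(\Theta)+1,\qquad
v(c-c(0))\geq1,\qquad v(f-f(0))\geq1.
\end{equation}
Say that $A$ is \emph{small} if
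$A(0)\,\phi(A(0))\cdots\phi^{j-1}(A(0))\equiv0\pmod\m$ for some $j\geq1$.

\begin{lemma}\label{lem:fix}
Let $A,B\in M_n(\gS)$ with $A$ small, and put
$$\mathcal T(\Theta)=\quo(u^{p-1})\,c(0)\,A(0)\,\phi(\Theta(0))\,B(0).$$
Let $\Psi$ map a ball $\{v\geq a\}$ of $M_n(R)$ to itself, and assume that
\begin{equation}\label{eq:lip}
v\big(\Psi(\Theta)-\Psi(\tilde\Theta)-\mathcal T(\Theta-\tilde\Theta)\big)
\geq v(\Theta-\tilde\Theta)+1 .
\end{equation}
Then $\Psi$ has exactly one fixed point in this ball.
\end{lemma}

\begin{proof}
The map $\mathcal T$ is additive and does not decrease $v$. By induction,
\eqref{eq:lip} holds for $\Psi^j$ and $\mathcal T^j$. As $A$ is small, some
$\mathcal T^j$ increases $v$ by a fixed positive amount. Then $\Psi^j$ is a
contraction.
\end{proof}

\begin{prop}\label{prop:cris}
Let $V$ be crystalline, with $\lambda_\kappa$ in $[0,r_\kappa]$ and $A$ small.
Then $C=p\,\phi(\Gamma)$ satisfies $v(C)\geq p$. So the conclusion of
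Corollary~\ref{cor:frame} also holds for $q=p-1$.
\end{prop}

\begin{proof}
Here $\Gamma(0)=0$, so $\Theta=E\Gamma/u$ lies in $M_n(R)$. By
\eqref{eq:theta} it is fixed by the map
$$\Psi(\Theta)=-\quo(A'B)+\quo\big(u^{p-1}cA\,\phi(\Theta)B\big).$$
This map satisfies \eqref{eq:lip}, by \eqref{eq:est}. Since $\quo(A'B)$ is
integral, it preserves every ball $\{v\geq a\}$ with $a\leq0$. By uniqueness of
the fixed point, $v(\Theta)\geq0$. Hence $C=u^pc\,\phi(\Theta)$ has valuation
at least $p$.
\end{proof}

\section{The inequalities}

\subsection{An adapted basis}

The following lemma is a version of an argument of Chen and Nie \cite{CN},
which is also used in \cite{BGK}. We write $\ord$ for the $u$-adic order; the
order of a vector is the least order of its coordinates.

\begin{lemma}\label{lem:basis}
Let $V$ be semi-stable. There are a basis of $\gM$ and a suitably numbered
system of inertial weights $(\mu_\sigma)$ of the semisimplified reduction, such
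that $|\mu_\sigma|=\ord\det\bar A_\sigma$ and
$$\ord\big((\wedge^m\bar A_\sigma)\,w\big)\leq
\max\{\mu_{\sigma,J}:w_J\neq0\}$$
for all $\sigma$, all $m$ and all non-zero $w\in\wedge^m\bar\F^n$.
\end{lemma}

\begin{proof}
We shall find a basis and, for each $\sigma$, a permutation $\tau$ and rational
numbers $\alpha_i,\beta_j$ such that
\begin{equation}\label{eq:adapted}
\ord(\bar A_\sigma)_{ij}\geq\beta_j-\alpha_i,\quad
\text{with equality if and only if }i=\tau(j),
\end{equation}
and such that the $\mu_{\sigma,j}=\beta_j-\alpha_{\tau(j)}$ form a system of
inertial weights. This is enough. Indeed, the minor of index $(I,J)$ then has
order at least $\beta_J-\alpha_I$, with equality exactly when $I=\tau(J)$. If
$J$ minimises $\beta_J$ subject to $w_J\neq0$, the coordinate $\tau(J)$ of
$(\wedge^m\bar A_\sigma)w$ has order $\mu_{\sigma,J}$.

Suppose first that $\bar\gM[1/u]$ is simple, and take $\eta_i$, $y_i$ as in
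\eqref{eq:simple}. Put $\nu(\sum f_i\eta_i)=\min(\ord f_i+y_i)$, so that
$\nu(\phi x)=p\,\nu(x)$. In the component of $\bar\gM$ indexed by that of
$\eta_i$, choose $\epsilon_i$ with $\nu(\epsilon_i)\in y_i+\Z$ as small as
possible. After multiplying the $\eta_i$ by monomials, which preserves the form
\eqref{eq:simple}, we have $\nu(\epsilon_i-\eta_i)>y_i$. The $y_i$ of one
component are distinct modulo $\Z$. So every non-zero element of that component
has the same leading term as some $bu^j\epsilon_i$ with $j\geq0$. Hence the
$\epsilon_i$ form a basis of $\bar\gM$ over $\F[[u]]$. Moreover
$$\nu\Big(\sum f_i\epsilon_i\Big)=\min(\ord f_i+y_i),\qquad
\nu\big(\phi(\epsilon_{i-1})-b_iu^{m_i}\epsilon_i\big)>py_{i-1}.$$
This is \eqref{eq:adapted}, with $y_i$ attached to the row of $\epsilon_i$ and
$py_{i-1}$ to the column of $\phi(\epsilon_{i-1})$.

In general, intersect $\bar\gM$ with a Jordan--H\"older filtration of
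$\bar\gM[1/u]$, and lift such bases of the graded pieces to $\gM$. Then
$\bar A_\sigma$ is block upper triangular. Subtract $lt$ from all the
$\alpha_i$ and $\beta_j$ of the $l$-th block. For $t$ large, \eqref{eq:adapted}
holds.
\end{proof}

\subsection{Zeros of Pl\"ucker vectors}

\begin{theo}\label{th:ineq}
Let $V$ be semi-stable, in situation (a) or (b).

\noindent i) The semisimplified reduction has a system of inertial weights with
$\mu_\sigma\preceq\sum_{\kappa|\sigma}\lambda_\kappa$ and with the following
property. Choose any intervals with integer endpoints and lengths
$r_\kappa\geq1$, such that $\sum_{\kappa|\sigma}(r_\kappa-1)\leq p-2$ for all
$\sigma$. Write $\lambda_\kappa=\lambda^\flat_\kappa+\lambda^\sharp_\kappa$,
where $\lambda^\flat_{\kappa,j}$ is the point of the interval of index $\kappa$
nearest to $\lambda_{\kappa,j}$. Then each $\mu_\sigma$ is the spectrum of a
matrix
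$$\textstyle\sum_{\kappa|\sigma}H_\kappa+H_0+[M,M^*],$$
where $H_\kappa$ is Hermitian with spectrum $\lambda^\flat_\kappa$, $H_0$ is
Hermitian with spectrum $\preceq\sum_{\kappa|\sigma}\lambda^\sharp_\kappa$, and
$\rk M^j\leq\rk N^j$ for all $j$. In particular $H_0=0$ if the intervals
contain all the weights.

\noindent ii) Suppose that $V$ is crystalline, that $\lambda_\kappa$ is in
$[0,r_\kappa]$, and that \eqref{eq:bound} holds. Then there is a system with
$\mu_\sigma\in\Horn((\lambda_\kappa)_{\kappa|\sigma})$ for all $\sigma$.
\end{theo}

\begin{proof}
i) Take the basis and the system of Lemma~\ref{lem:basis}. Fix $\sigma$ and
drop it from the notation. The matrix $\wedge^mA$ is divisible by
$\prod_\kappa(u-\pi_\kappa)^{\ell_m(\lambda_\kappa)}$, and for $m=n$ the
quotient is a unit. Applying the lemma to the standard basis vectors of
$\wedge^m\F^n$ gives $\mu\preceq\sum\lambda_\kappa$.

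Let $Y$ be given by Corollary~\ref{cor:frame}. Fix $\kappa$, put
$x=u-\pi_\kappa$, and work over $\bar L[[x]]$. By \eqref{eq:frame}, the matrix
$Z=Y\exp(-N_0\log(u/\pi_\kappa))$ satisfies
$$uZ'+p\,\phi(\Gamma)Z\equiv0\pmod{x^{r_\kappa-1}}.$$
This differential equation is regular at $x=0$. Let $Z_0$ be its exact solution
with the same value as $Z$ at $x=0$. Then $Z_0^{-1}Z\equiv1\pmod{x^{r_\kappa}}$.

By \eqref{eq:conn} we have $u(AZ_0)'=-\Gamma AZ_0$, and $\Gamma$ has at most a
simple pole. So the lattice $(AZ_0)^{-1}\bar L[[x]]^n$ is stable under
$x\,d/dx$. In characteristic $0$ such a lattice is graded, so it equals
$h\,x^{-\lambda_\kappa}\bar L[[x]]^n$ for some $h\in\GL_n(\bar L)$. Therefore
\begin{equation}\label{eq:local}
AZ=Z_2\,x^{\lambda_\kappa}Z_1h^{-1},\qquad
Z_2\in\GL_n(\bar L[[x]]),\quad Z_1\equiv1\pmod{x^{r_\kappa}}.
\end{equation}
Let $F_\kappa$ be the filtration of $D=\bar L^n$ split by the columns of $h$,
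with weights $\lambda^\flat_{\kappa,j}$. Let $F_\infty$ be the filtration split
by the standard basis, with weights $-\mu_j$.

Let $W\subset D$ be $N_0$-stable of dimension $m$. Let $w$ be a Pl\"ucker
vector of $W$ which is integral and has non-zero reduction. A unipotent
operator preserving $W$ fixes $w$, so $\wedge^m(AY)w=\wedge^m(AZ)w$. The minor
$(I,J)$ of $Z_1$ has $x$-adic order at least $r_\kappa|I\setminus J|$. The
entries of $\lambda_\kappa^\flat$ differ by at most $r_\kappa$, so
$$\lambda_{\kappa,I}+r_\kappa|I\setminus J|\geq
\lambda^\flat_{\kappa,J}+\ell_m(\lambda^\sharp_\kappa).$$
By \eqref{eq:local} and \eqref{eq:deg}, the vector $\wedge^m(AY)w$ vanishes at
$\pi_\kappa$ to order at least
$\deg_{F_\kappa}W+\ell_m(\lambda^\sharp_\kappa)$.

The coordinates of this vector are integral power series, and its reduction is
$(\wedge^m\bar A)\bar w$. Weierstrass division and Lemma~\ref{lem:basis} give
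$$\sum_{\kappa|\sigma}\big(\deg_{F_\kappa}W+\ell_m(\lambda^\sharp_\kappa)\big)
\leq\ord\big((\wedge^m\bar A)\bar w\big)
\leq\max\{\mu_J:w_J\neq0\}=-\deg_{F_\infty}W.$$
For $W=D$ there is equality. Now apply Proposition~\ref{prop:KN} to the
$F_\kappa$ and $F_\infty$, with $\beta=\sum\lambda^\sharp_\kappa$. The matrix
$-H_\infty$ has spectrum $\mu$.

ii) The conclusion is compatible with direct sums, so we may assume that $V$ is
irreducible. The part of slope $0$ of its filtered $\phi$-module satisfies
$0\leq t_H\leq t_N=0$, so it is a weakly admissible submodule. If it is
everything, all the weights vanish, and $\mu_\sigma=0$ by i). Otherwise it is
zero. As the $\phi$-module is $(\gM/u\gM)[1/p]$, the matrix $A$ is then small.
We repeat the proof of i), using Proposition~\ref{prop:cris} in place of
Corollary~\ref{cor:frame}.
\end{proof}

Part ii) is the implication i) $\Rightarrow$ ii) of Theorem~\ref{th:iff}.

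\section{An interpolation problem}

This section involves no Galois representations. In its first two subsections,
$\F=\bar\F_p$, the points $z_1,\dots,z_l\in\F$ are distinct, and the integers
$r_1,\dots,r_l\geq1$ satisfy $\sum(r_\kappa-1)\leq p-1$. Put
$x_\kappa=u-z_\kappa$ and
$$\cR_\kappa=\F+x_\kappa^{r_\kappa}\F[[x_\kappa]]
=\{g\in\F[[x_\kappa]]:g'\equiv0\bmod x_\kappa^{r_\kappa-1}\}.$$
Let $\ord_\kappa$ be the order at $z_\kappa$. We add an index $\infty$, with
$\cR_\infty=\F$ and $\ord_\infty=-1-\deg$.

\subsection{Spaces of polynomials}

Let $U\subset\F[u]$ be a subspace of finite dimension $m\geq1$. Let
$a_{\kappa,1}<\dots<a_{\kappa,m}$ be the values of $\ord_\kappa$ on
$U\setminus0$, and let $d_1<\dots<d_m$ be those of the degree. Put
$U_\kappa=\cR_\kappa U$. For $a\in\Z$, let $n_\kappa(a)$ be the number of
values less than $a$ taken by $\ord_\kappa$ on $U_\kappa$. This is the
codimension in $U_\kappa$ of the elements of order at least $a$. The function
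$$\gamma_\kappa(a)=a-n_\kappa(a)$$
is non-decreasing.

For $\kappa\neq\infty$ we have $U_\kappa=U+x_\kappa^{t_\kappa}\F[[x_\kappa]]$,
where $t_\kappa=a_{\kappa,1}+r_\kappa$. So for $a\geq t_\kappa$, the number
$\gamma_\kappa(a)$ equals the codimension $c_\kappa$ of $U_\kappa$ in
$\F[[x_\kappa]]$. Define
\begin{equation}\label{eq:delta}
\delta(U)=-m^2-\sum_{\kappa,i}\gamma_\kappa(a_{\kappa,i})
=\sum_i(d_i-i+1)-\sum_{\kappa\neq\infty}\sum_i\min(a_{\kappa,i}-i+1,c_\kappa),
\end{equation}
where the first sum includes $\kappa=\infty$.

The next lemma adapts the dimension theorem of Eisenbud and Harris \cite{EH}.
The difficulty is that the Wronskian of $U$ may vanish.

\begin{lemma}\label{lem:EH}
We have $\delta(U)\geq0$. If $\mathcal Z$ is an irreducible closed subvariety
of a Grassmannian of subspaces of $\F[u]_{<h}$, then
$\dim\mathcal Z\leq\delta(U)$ for general $U\in\mathcal Z$.
\end{lemma}

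\begin{proof}
Let $\Omega=\{s_1<s_2<\cdots\}\subset\N$ have a complement with $c$ elements.
The sequence $s_i-i+1$ is non-decreasing and eventually equal to $c$. Put
$\theta(\Omega)=\sum_i\big(c-(s_i-i+1)\big)$.

In this proof $\kappa\neq\infty$. Let $\Omega_\kappa$ be the set of orders of
$U_\kappa$. Let $\tilde U\supset U$ be the space of polynomials that lie in
every $U_\kappa$, and let $\Omega$ be its set of degrees. By the Chinese
remainder theorem, the complement of $\Omega$ has $c=\sum c_\kappa$ elements.

Put $Q=\prod x_\kappa^{r_\kappa-1}$. The space $\tilde U$ is stable under
multiplication by every polynomial $g$ with $Q\mid g'$. There is such a $g$ of
each degree $j\geq p$: subtract from $u^j$ a primitive, of degree less than
$p$, of the remainder of $ju^{j-1}$ modulo $Q$. So $\Omega$ contains every
integer $\geq s_1+p$, where $s_1=\min\Omega$.

Consider the elements of $\tilde U$ of degree less than $s_1+p$. They form a
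space of some dimension $m_1$, whose degrees are distinct modulo $p$. By
Vandermonde's formula its Wronskian is non-zero, of degree
$m_1c-\theta(\Omega)$. This Wronskian vanishes at $z_\kappa$ to order at least
$m_1c_\kappa-\theta(\Omega_\kappa)$. Hence
$\theta(\Omega)\leq\sum\theta(\Omega_\kappa)$, and
$$\sum_i(d_i-i+1)\geq mc-\theta(\Omega)\geq
\sum_\kappa\big(mc_\kappa-\theta(\Omega_\kappa)\big)
=\sum_{\kappa,i}\gamma_\kappa(a_{\kappa,i}).$$
The last equality holds because
$\theta(\Omega_\kappa)=\sum_{a\in\Omega_\kappa}(c_\kappa-\gamma_\kappa(a))$,
and the elements of $\Omega_\kappa$ other than the $a_{\kappa,i}$ are at least
$t_\kappa$. Thus $\delta(U)\geq0$.

For the second claim we use induction on $\dim\mathcal Z$. The locus in
$\mathcal Z$ where the $d_i$ take their general values is the non-vanishing
locus of one Pl\"ucker coordinate. If $\dim\mathcal Z>0$, its complement is
non-empty and of codimension one. On that complement the $d_i$ do not increase
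and one of them drops. The $a_{\kappa,i}$, and hence the $c_\kappa$, do not
decrease. By \eqref{eq:delta}, $\delta$ drops by at least one, and we conclude
by induction.
\end{proof}

\subsection{Solving the system in characteristic $p$}

\begin{prop}\label{prop:interp}
Let $\nu_1,\dots,\nu_l\in\N^n$ and $\mu\in\Horn(\nu_1,\dots,\nu_l)$. There are
$g_\kappa\in\GL_n(\cR_\kappa)$ such that no non-zero row $f\in\F[u]^n$
satisfies
$$\deg f_j<\mu_j,\qquad\ord_\kappa(fg_\kappa)_j\geq\nu_{\kappa,j}
\qquad(1\leq j\leq n,\ 1\leq\kappa\leq l).$$
\end{prop}

The entries of $\nu_\kappa$ are not assumed to be bounded by $r_\kappa$. We
argue by induction on the kernel of a general solution, as Schofield \cite{Sch}
and Belkale \cite{Bel} do.

\begin{proof}
Put $\nu_\infty=-\mu$, and for the moment let $\mu\in\N^n$ be arbitrary. Sums
over $\kappa$ now include $\infty$. Put $|\nu|=\sum|\nu_\kappa|$. For
$g\in\prod_\kappa\GL_n(\cR_\kappa)$, let $\mathcal S(g)$ be the space of rows
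$f$ with $\ord_\kappa(fg_\kappa)_j\geq\nu_{\kappa,j}$ for all $\kappa$ and $j$.
Let $s(\nu)$ be the minimum of $\dim\mathcal S(g)$. Let $D(g)$ be $\F^n$ with
the filtrations $F_\kappa$ split by the columns of the constant term of
$g_\kappa$, with weights $\nu_{\kappa,j}$.

\smallskip
\emph{Claim. Every $D(g)$ has a subspace of degree at least $s(\nu)+|\nu|$.}
\smallskip

The claim implies the proposition. Indeed, if $\mu\in\Horn(\nu_1,\dots,\nu_l)$,
then $|\nu|=0$, and Proposition~\ref{prop:ss} forces $s(\nu)=0$. Choose $g$
with $\mathcal S(g)=0$ and replace each $g_\kappa$ by $g_\infty^{-1}g_\kappa$.

We prove the claim by induction on $n$, the case $n=0$ being trivial. If
$s(\nu)=0$, take the whole space. Assume that $s(\nu)>0$. Only the $g_\kappa$
modulo a fixed large power of $x_\kappa$ matter, so $g$ ranges over an
irreducible variety $\mathcal G$. The conclusion is a closed condition on $g$.
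It is therefore enough to prove it on a dense subset.

Over the open set where $\dim\mathcal S(g)=s(\nu)$, the pairs $(g,f)$ with
$f\in\mathcal S(g)$ form a vector bundle. View $f$ as a linear map
$\F^n\to\F[u]$, with image $U$. On a dense open subset $\mathcal I$ of the
bundle, the dimension $m\geq1$ of $U$ and the numbers $a_{\kappa,i}$ are
constant.

We bound $\dim\mathcal I=\dim\mathcal G+s(\nu)$. By Lemma~\ref{lem:EH}, $U$
moves in a family of dimension at most $\delta(U)$. Given $U$, the map $f$
depends on $mn$ parameters. Given $f$, the condition on the $j$-th column of
$g_\kappa$ is linear, of codimension $n_\kappa(\nu_{\kappa,j})$, because $f$
maps $\cR_\kappa^n$ onto $U_\kappa$. Thus
$s(\nu)\leq\delta(U)+mn-\sum n_\kappa(\nu_{\kappa,j})$, that is,
\begin{equation}\label{eq:count}
s(\nu)+|\nu|\leq m(n-m)+\sum_{\kappa,j}\gamma_\kappa(\nu_{\kappa,j})
-\sum_{\kappa,i}\gamma_\kappa(a_{\kappa,i}).
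\end{equation}

Fix $(g,f)\in\mathcal I$. Let $\nu^0_\kappa$ and $\nu^1_\kappa$ be the types of
the filtrations induced on $\ker f$ and on $D(g)/\ker f$. Together they make up
$\nu_\kappa$. If $y\in F_\kappa^a$, then
$\ord_\kappa f(y)\geq\min(a,t_\kappa)$, because $g_\kappa$ is constant modulo
$x_\kappa^{r_\kappa}$; here $t_\infty=+\infty$. So
$\gamma_\kappa(\ord_\kappa f(y))\geq\gamma_\kappa(a)$ whenever $f(y)\neq0$.
With $\nu^1_\kappa$ in increasing order, it follows that
$\gamma_\kappa(a_{\kappa,i})\geq\gamma_\kappa(\nu^1_{\kappa,i})$ for all $i$.
Then \eqref{eq:count} gives
$$s(\nu)+|\nu|\leq m(n-m)-\sum_{\kappa,j}n_\kappa(\nu^0_{\kappa,j})+|\nu^0|.$$

Now take any $g^0$ for the problem of type $\nu^0$. Among the linear maps
$\F^{n-m}\to U$, those in $\mathcal S(g^0)$ are cut out by at most
$\sum n_\kappa(\nu^0_{\kappa,j})$ linear equations. So the right side is at
most $s(\nu^0)+|\nu^0|$. By induction, $\ker f$ has a subspace of at least this
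degree. Since $\mathcal I$ has dense image in $\mathcal G$, the claim follows.
\end{proof}

\subsection{Lifting to characteristic zero}

\begin{prop}\label{prop:model}
Let $z_1,\dots,z_e\in\bar\Z_p$ be distinct. Let $r_\kappa\geq1$ satisfy
$\sum(r_\kappa-1)\leq p-1$, let $\lambda_\kappa$ have entries in
$[0,r_\kappa]$, and let $\mu\in\Horn(\lambda_1,\dots,\lambda_e)$, in any order.
There are $A\in M_n(\bar\Z_p[u])$ and $h_\kappa\in\GL_n(\bar\Q_p)$ such that
for all $j$:
\begin{itemize}
\item[i)] the $j$-th column of $A-u^\mu$ has degree less than $\mu_j$;
\item[ii)] the $j$-th column of $Ah_\kappa$ is divisible by
$(u-z_\kappa)^{\lambda_{\kappa,j}}$.
\end{itemize}
If all the $z_\kappa$ have the same reduction $\bar z$, we can also arrange
that $\bar A=(u-\bar z)^\mu$.
\end{prop}

\begin{proof}
We use induction on $e$. For $e=1$, take $A=(u-z_1)^\mu$.

Suppose first that the $z_\kappa$ fall into at least two residue classes $P$,
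with reductions $\bar z_P$. By \eqref{eq:KT} there are
$\nu_P\in\Horn((\lambda_\kappa)_{\kappa\in P})$ such that
$\mu\in\Horn((\nu_P))$. Induction gives matrices $A_P$ and $h_\kappa$ for each
class, with $\bar A_P=(u-\bar z_P)^{\nu_P}$. Put
$Q_P=\prod_{\kappa\in P}(u-z_\kappa)^{r_\kappa-1}$.

Apply Proposition~\ref{prop:interp} to the points $\bar z_P$, the integers
$1+\deg Q_P$ and the lists $\nu_P$. It gives matrices $\bar g_P$, which we may
take to be polynomial. Lift $\bar g_P$ to $g_P\in M_n(\bar\Z_p[u])$. The
remainder of $g_P'$ modulo $Q_P$ has degree at most $p-2$ and reduces to zero.
After subtracting a primitive of it, we may assume that $Q_P\mid g'_P$.

Let $\mathcal M_P$ be the quotient of $\bar\Z_p[u]^n$ by the submodule
generated by the rows of $A_P$. By i) it is spanned over $\bar\Z_p$ by the
$|\nu_P|$ monomials of degree less than $\nu_{P,j}$ in the $j$-th coordinate.
It has rank $\deg\det A_P=|\nu_P|$, so it is free. The map
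$$\{f\in\bar\Z_p[u]^n:\deg f_j<\mu_j\}\longrightarrow\bigoplus_P\mathcal M_P,
\qquad f\mapsto(fg_P),$$
is a map between free modules of rank $|\mu|$. Its reduction is injective by
the choice of the $\bar g_P$, so it is bijective. We can thus correct each row
of $u^\mu$ to obtain a matrix $A$ satisfying i), with
$Ag_P\in M_n(\bar\Z_p[u])A_P$ for all $P$. For $\kappa\in P$, the matrix $g_P$
is congruent modulo $(u-z_\kappa)^{r_\kappa}$ to the invertible matrix
$g_P(z_\kappa)$. So ii) holds with $g_P(z_\kappa)h_\kappa$ in place of
$h_\kappa$.

Suppose now that $e\geq2$ and that all the $z_\kappa$ are congruent. Let
$\alpha$ be a difference $z_\kappa-z_1$ of least valuation. The previous case
applies to the points $(z_\kappa-z_1)/\alpha$ and gives a matrix $\tilde A$.
Then $A(u)=\tilde A((u-z_1)/\alpha)\,\alpha^\mu$ satisfies i) and ii), is
integral, and reduces to $(u-\bar z)^\mu$.
\end{proof}

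\section{Construction of crystalline lifts}

We prove that ii) implies i) in Theorem~\ref{th:iff}. We are in situation (b),
with the notation of Section 3.

\subsection{A first approximation}

Let $(\mu_\sigma)$ be as in ii). Its entries are non-negative. Suppose that all
the exponents of some irreducible summand of $\bar\rho$ vanish. That summand is
an unramified character, and each $\sum_{\kappa|\sigma}H_\kappa$ has a non-zero
vector in its kernel. The $H_\kappa$ are positive semi-definite, so they all
kill this vector. We can then remove one zero from every $\mu_\sigma$ and every
$\lambda_\kappa$, lift the character to an unramified one, and use induction on
$n$. So we may assume that there is no such summand.

By \eqref{eq:simple}, the $\phi$-module of $\bar\rho$ has a basis in which the
Frobenius matrix is $(\bar w_\sigma u^{\mu_\sigma})_\sigma$, with
$\bar w_\sigma$ a constant monomial matrix. Apply Proposition~\ref{prop:model}
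to the points $(\pi_\kappa)_{\kappa|\sigma}$, and multiply the result on the
left by a lift of $\bar w_\sigma$. After enlarging $L$, we obtain
$A_0\in M_n(\gS)$ with reduction $(\bar w_\sigma u^{\mu_\sigma})_\sigma$. It is
small, because every cycle \eqref{eq:simple} has a positive exponent.

Up to a unit of $\O$, the polynomial $\det A_{0,\sigma}$ is monic of degree
$|\mu_\sigma|$. It is divisible by
$\prod_{\kappa|\sigma}(u-\pi_\kappa)^{|\lambda_\kappa|}$, which has the same
degree. So the two agree up to a unit, and
$$A_{0,\sigma}=Z_\kappa\,(u-\pi_\kappa)^{\lambda_\kappa}h_\kappa^{-1}$$
with $Z_\kappa$ invertible at $\pi_\kappa$ and $h_\kappa$ constant. Thus the
elementary divisors of $A_0$ are given by the $\lambda_\kappa$, and
$A_0'A_0^{-1}$ has at most simple poles. It follows that
$$B_0=EQA_0^{-1}\qquad\text{and}\qquad\Theta_0=-EA_0'A_0^{-1}$$
are polynomial matrices. They are integral by Gauss's lemma.

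\subsection{End of the proof}

Let $\Theta\in M_n(R)$ with $v(\Theta)\geq0$. Apply Lemma~\ref{lem:frame} with
$N_0=0$ and $C=u^pc\,\phi(\Theta)$, and call the result $Y=Y(\Theta)$. As
$\deg Y_\sigma'<\deg Q_\sigma$, we have
\begin{equation}\label{eq:Y}
Y'+u^{p-1}c\,\phi(\Theta)Y=Q\quo\big(u^{p-1}c\,\phi(\Theta)Y\big).
\end{equation}
Define
$$\Psi(\Theta)=\Theta_0+A_0Y^{-1}\quo\big(u^{p-1}c\,\phi(\Theta)Y\big)B_0.$$
This map preserves the ball $\{v\geq0\}$. Lemma~\ref{lem:frame} gives
$$v(Y-1)\geq p,\qquad
v\big(Y(\Theta)-Y(\tilde\Theta)\big)\geq p+v(\Theta-\tilde\Theta).$$
With \eqref{eq:est}, this shows that $\Psi$ satisfies \eqref{eq:lip} for the
pair $(A_0,B_0)$. By Lemma~\ref{lem:fix} it has a fixed point $\Theta$.

Put $A=A_0Y^{-1}$ and $B=YB_0=EQA^{-1}$. By \eqref{eq:Y},
$$-A'B+u^{p-1}cA\,\phi(\Theta)B
=-A_0'B_0+A_0Y^{-1}\big(Y'+u^{p-1}c\,\phi(\Theta)Y\big)B_0
=Q\Psi(\Theta)=Q\Theta.$$
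This is \eqref{eq:theta}. So $\Gamma=u\Theta/E$ satisfies \eqref{eq:conn} on
the disc $v(u)\geq1$, and $\Gamma(0)=0$.

The formula $\Gamma=-uA'A^{-1}+pA\,\phi(\Gamma)A^{-1}$ extends $\Gamma$
meromorphically to the discs $v(u)\geq p^{-j}$, one after the other. Where
$v(u)<1$ the matrix $A$ is invertible, so the poles of $\Gamma$ there are those
of $\phi(\Gamma)$, with the same orders. By induction on $j$, the matrix
$\Pi\,\Gamma$ is holomorphic on the open unit disc.

Theorem~\ref{th:kisin} now gives a crystalline representation $V$. Since
$Y\in1+\m M_n(\gS)$, the matrices $A$ and $A_0$ have the same elementary
divisors and the same reduction. So $V$ has weights $(\lambda_\kappa)$, and its
semisimplified reduction agrees with $\bar\rho$ on $G_\infty$, hence on $G_K$.
After a sufficiently ramified extension of $L$, some stable lattice has
semisimple reduction. This lattice lifts $\bar\rho$, and Theorem~\ref{th:iff}
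is proved. \hfill$\square$

\section{Consequences}

\subsection{The cohomology of varieties}

\begin{proof}[Proof of Theorem~\ref{th:geom}]
We may replace $K$ by the completion of its maximal unramified extension, which
puts us in situation (a). By Tsuji's comparison theorem \cite{Tsu}, the dual of
$H^r_{\text{\'et}}(X_{\bar K},\Q_p)$ is semi-stable, with Hodge--Tate weights
$\lambda$ and monodromy $N$. If $e(r-1)<p-1$, apply Theorem~\ref{th:ineq} i)
with all the intervals equal to $[0,\max(r,1)]$. If $e(r-1)=p-1$ and $N=0$,
apply part ii); in this case $\mu\preceq e\lambda$ is Ky Fan's inequality for a
sum of Hermitian matrices.
\end{proof}

\begin{cor}\label{cor:weyl}
In Theorem~\ref{th:geom}, for every integer $a$,
$$\#\{j:\mu_j>ea\}\leq e\sum_{i>a}h^{i,r-i}+\rk N,\qquad
\#\{j:\mu_j<ea\}\leq e\sum_{i<a}h^{i,r-i}+\rk N.$$
\end{cor}

\begin{proof}
For each $i$, take the sum of the eigenspaces of $H_i$ with eigenvalue at most
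$a$, and intersect all these spaces with $\ker M^*$. On the intersection, the
Hermitian form of $\sum H_i+[M,M^*]$ is at most $ea\|\cdot\|^2$. The min--max
principle gives the first inequality, and the second is symmetric.
\end{proof}

By comparison, the bound that $\mu\preceq e\lambda$ gives directly for the
first number is $e\sum_{i>a}(i-a)h^{i,r-i}$.

\subsection{Ramification at least equal to the dimension}

\begin{cor}
Let $K/\Q_p$ be finite, with $e\geq n$. Let all the $\lambda_\kappa$ equal one
list $\lambda$ in $[0,r]$, where $e(r-1)\leq p-1$. For a semisimple $\bar\rho$
the following are equivalent: it has a crystalline lift with these weights; it
has a semi-stable lift with these weights; it has a system of inertial weights
with $\mu_\sigma\preceq e\lambda$ for all $\sigma$.
\end{cor}

\begin{proof}
By Theorems~\ref{th:iff} and \ref{th:ineq}, it suffices to show that an integer
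list $\mu\preceq e\lambda$ lies in $\Horn(\lambda,\dots,\lambda)$. The
Schur--Horn theorem gives a Hermitian $H$ with spectrum $\lambda$ and diagonal
$\mu/e$. Let $\zeta\in\C$ be a primitive $e$-th root of unity and put
$t=\diag(\zeta,\dots,\zeta^n)$. Since $e\geq n$, we have
$\sum_{j=1}^et^jHt^{-j}=\diag(\mu)$.
\end{proof}

\subsection{Limits of the statements}

\emph{The bound.} Let $K=\Q_p$ and $p>2$. By a result of Berger and Breuil
\cite[Th\'eor\`eme 3.2.1]{Ber}, some crystalline representation with weights
$(0,p+1)$ has irreducible reduction. The list $(0,p+1)$ is not a system of
inertial weights of that reduction, since the $(p+1)$-th power of a fundamental
character of level $2$ has level $1$. So $p-1$ cannot be replaced by $p$ in
\eqref{eq:bound}.

\medskip

\noindent\emph{The monodromy.} Let $K=\Q_p$, $p\geq5$, $\lambda=(0,0,3)$ and
$\mu=(1,1,1)$. Then $\mu\preceq\lambda$, and
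$\diag(\mu)=\diag(\lambda)+[M,M^*]$ for the matrix $M$ whose only non-zero
entries are $M_{12}=1$ and $M_{23}=\sqrt2$. Yet no semi-stable representation
has these Hodge--Tate and inertial weights. Indeed, the argument of
Corollary~\ref{cor:weyl} would give $\rk N=2$, so the Frobenius slopes would be
$0,1,2$. The line of slope $0$ would be a weakly admissible submodule. It would
give an unramified constituent, and hence an inertial weight $0$. An exact
criterion for semi-stable lifts therefore needs more than the conditions of
Theorem~\ref{th:ineq}, and we leave it open.

\end{document}
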